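\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ev}{\mathrm{ev}}

\title{Exotic symplectic forms on products of two-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that symplectic forms on rational homogeneous spaces need not be standard. For every $n\geq 5$, the manifold $(S^2)^n$ carries infinitely many pairwise non-symplectomorphic symplectic forms, all cohomologous and deformation equivalent to one product form. The strategy resembles Ning's construction (\cite{Ning}) of cohomologous forms with different Gromov widths. To keep infinitely many forms in one class, we let Hirzebruch surfaces degenerate along Lagrangian tori. To tell the forms apart, we multiply two of the Hopf classes of McDuff and Smith-Ward.
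\end{abstract}

\section{Introduction}
A {\bf rational homogeneous space} is a quotient $G/P$ of a complex semisimple group by a parabolic subgroup. In real dimension at most $4$, these spaces are $S^2$, $\CC\PP^2$ and $S^2\times S^2$, and every symplectic form on them is symplectomorphic to a K\"ahler form. In dimension $4$ this is the outcome of work of Gromov, McDuff, Taubes, Li-Liu and Lalonde-McDuff (\cite{Gromov,McDuff90,Taubes,LiLiu,LM}). It leads to the following uniqueness problem, whose best known instance is that of $\CC\PP^n$ (see \cite{Salamon} and \cite[Chapter 14]{MSbook}).

\begin{problem}\label{prob:unique}
Let $X$ be a rational homogeneous space, for example $(S^2)^n=(\CC\PP^1)^n$. Is every symplectic form on $X$ symplectomorphic to a K\"ahler form of $X$?
\end{problem}

Two symplectic forms are {\bf deformation equivalent} if a path of symplectic forms joins them. Such forms have the same Chern classes and Gromov-Witten invariants, so one may hope at least for a weaker kind of uniqueness.

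\begin{problem}\label{prob:weak}
Is the answer to Problem \ref{prob:unique} positive for forms which are cohomologous and deformation equivalent to a K\"ahler form of $X$?
\end{problem}

By Moser's argument, every K\"ahler form of $(\CC\PP^1)^n$ is symplectomorphic to a {\bf product form}, that is, a sum of area forms on the factors. Hence the next theorem answers both problems in the negative.

\begin{theorem}\label{thm:main}
For every $n\geq 5$ there are a product form $\Omega_0$ and symplectic forms $\Omega_1,\Omega_2,\dots$ on $(S^2)^n$ such that
\begin{itemize}
\item every $\Omega_k$ is cohomologous and deformation equivalent to $\Omega_0$;
\item $\Omega_k$ and $\Omega_l$ are not symplectomorphic when $k\neq l$;
\item for $k\geq1$, $\Omega_k$ is not symplectomorphic to any product form.
\end{itemize}
\end{theorem}

Allowing other complex structures does not restore uniqueness.

\begin{corollary}\label{cor:kahler}
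For all but finitely many $k$, the form $\Omega_k$ is not K\"ahler for any complex structure on $(S^2)^n$.
\end{corollary}

Our construction resembles that of Ning \cite{Ning}, who built on an example of Ruan \cite{Ruan}. There one stabilizes a pair of four-dimensional models, identifies the results by a diffeomorphism whose action on cohomology is known, and matches the symplectic classes. The forms are then compared through holomorphic spheres inherited from dimension $4$. Ning's pair consists of a rational surface and an exotic copy of it, and it yields exotic forms on $(\CC\PP^2\#k\overline{\CC\PP^2})\times S^2$ for $k\geq2$. To reach a product of spheres in this way would require a symplectic exotic $S^2\times S^2$, and it would not address Problem \ref{prob:weak}. Our pair is instead $\CC\PP^1\times\CC\PP^1$ and the second Hirzebruch surface, and our spheres come from the $(-2)$-curve of the latter.

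The closest earlier results on deformation equivalent forms are due to McDuff \cite{McDuff87} and Smith-Ward \cite{SW}. McDuff found cohomologous, deformation equivalent, non-isotopic forms on $T^2\times S^2\times S^2$ by means of a Hopf invariant. Smith and Ward turned this invariant into a degree one class on moduli spaces of spheres, and obtained such forms on the product of $S^2$ with a cubic threefold. In both cases the forms are pullbacks of one another by diffeomorphisms. McDuff also produced non-symplectomorphic examples, on a blowup of $T^2\times(S^2)^3$. We use the same degree one class. What we add is a construction in which the product of two such classes is arbitrarily large, while the smooth manifold and the symplectic class stay fixed. We know of no earlier counterexample to either problem. The cases of $\CC\PP^n$, $(S^2)^3$ and $(S^2)^4$ are not decided here.

\section{Dimension $4$}
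Throughout, $S,S_0,S_1,\dots$ are copies of $\CC\PP^1$, and $\omega_S,\omega_0,\omega_1,\dots$ are their round forms of area $1$. Pullbacks by evident projections are left out of the notation.

\subsection{The degeneration of $S^2\times S^2$}
We start from the classical family of Hirzebruch surfaces, whose role in symplectic topology goes back to \cite{Gromov,AM}. Put
\[Q:=\{(z,[\xi_0:\xi_1],[u:v:w])\in\CC\times S_0\times\CC\PP^2\,|\,\xi_0^2u+\xi_1^2v+z\xi_0\xi_1w=0\}.\]
This is a holomorphic $\CC\PP^1$-bundle over $\CC\times S_0$. Let $Q_z$ be the surface over $z\in\CC$. Over $\CC^*$ we always identify $Q$ with $\CC^*\times S_0\times S$ through the bundle isomorphism
\begin{equation}\label{eq:triv}
(z,\xi,\eta)\longmapsto(z,\xi,[z\xi_1\eta_1:z\xi_0\eta_0:-\xi_0\eta_1-\xi_1\eta_0]).
\end{equation}
Since $\CC$ is contractible, there is also a smooth isomorphism of sphere bundles over $\CC\times S_0$,
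\begin{equation}\label{eq:smooth}
Q\cong\CC\times S_0\times S,
\end{equation}
which agrees with (\ref{eq:triv}) at $z=1$. We fix one. Let $A=[S_0\times pt]$ and $B=[pt\times S]$, and let $s,t\in H^2(Q;\ZZ)$ be the dual basis. By (\ref{eq:triv}), the hyperplane class of $\CC\PP^2$ pulls back to $s+t$.

\begin{proposition}\label{prop:sections}
For $z\neq0$, the holomorphic sections of $Q_z\to S_0$ in class $A$ are the spheres $S_0\times\{\eta\}$. A holomorphic section in class $A-B$ exists only for $z=0$. It is a unique curve $C$, and $H^1(C,TQ|_C)=0$.
\end{proposition}

\begin{proof}
The first claim is clear. A section in class $A-B$ has degree $0$ over $\CC\PP^2$, so $[u:v:w]$ is constant on it. The equation of $Q$ then forces $u=v=z=0$. Setting $w=1$, we see that the normal bundle of this curve is the kernel of
\[\OO^3\to\OO(2),\qquad(u,v,z)\mapsto\xi_0^2u+\xi_1^2v+\xi_0\xi_1z.\]
The kernel has rank $2$, degree $-2$ and no nonzero sections, so it is $\OO(-1)^2$. As $TC=\OO(2)$, the vanishing follows.
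\end{proof}

\begin{proposition}\label{prop:forms}
For $a>b>0$ there is a closed $2$-form $\kappa_{a,b}$ on $Q$ in the class $bt$ such that $\kappa_{a,b}=b\omega_S$ over $|z|\geq\frac12$, and $a\omega_0+\kappa_{a,b}$ is K\"ahler on every $Q_z$.
\end{proposition}

\begin{proof}
Let $\omega_{FS}$ be the Fubini-Study form of $\CC\PP^2$ with lines of area $1$. The form $\tau_0=(a-b)\omega_0+b\omega_{FS}$ lies in the class $as+bt$ and is K\"ahler on each $Q_z$. Over $\CC^*$ the same is true of $\tau_1=a\omega_0+b\omega_S$, so there $\tau_1-\tau_0=d\gamma$ for some $\gamma$. Take $\chi:\CC\to[0,1]$ equal to $0$ near the origin and to $1$ for $|z|\geq\frac12$. The form $\tau=\tau_0+d(\chi\gamma)$ restricts on $Q_z$ to $(1-\chi(z))\tau_0+\chi(z)\tau_1$, which is K\"ahler. Set $\kappa_{a,b}=\tau-a\omega_0$.
\end{proof}

In particular, $\kappa_{a,b}$ is an area form on each fiber of $Q\to\CC\times S_0$.

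\subsection{Thurston-Gompf's construction of taming forms}
Fix a connection on $Q\to\CC$ whose horizontal vectors project to zero in $S_0$, and which is the product connection of (\ref{eq:triv}) over $|z|\geq\frac12$. It exists by a partition of unity.

Let $(Y,\omega_Y)$ be a symplectic manifold with a compatible almost complex structure $J_Y$, and let $e:Y\to\CC$ be smooth. The pullback $e^*Q\to Y$ inherits a connection. Define $J_e$ on $e^*Q$ to be the complex structure of $Q_{e(y)}$ on vertical vectors and the lift of $J_Y$ on horizontal ones. Then $e^*Q\to Y\times S_0$ is holomorphic, and $J_e$ is the product structure where $|e|>\frac12$. The next statement is a quantitative case of the arguments in \cite{Thurston,Gompf}.

\begin{proposition}\label{prop:tame}
There is $\delta_{a,b}>0$, independent of $Y$, $J_Y$ and $e$, with the following property. Suppose that $|de|\leq\delta_{a,b}$ on $\{|e|\leq\frac12\}$, in the metric $\omega_Y(\cdot,J_Y\cdot)$. Then $a'\omega_0+\kappa_{a,b}+\omega_Y$ tames $J_e$ for every $a'\geq a$.
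\end{proposition}

\begin{proof}
Since $\omega_0$ is nonnegative on complex lines, we may take $a'=a$. Where $|e|>\frac12$, everything is a product. Elsewhere, write a tangent vector $V$ as a vertical vector $V_1$ plus the lift of $V_2\in TY$. The images in $TQ$ of the lifts of $V_2$ and $J_YV_2$ are the lifts of $de(V_2)$ and $de(J_YV_2)$. The part of $Q$ over $|z|\leq\frac12$ is compact. So there are $c,c'>0$, depending only on $a,b$, such that $|de|\leq\delta$ implies
\[(a\omega_0+\kappa_{a,b}+\omega_Y)(V,J_eV)\geq c|V_1|^2-c'\delta|V_1||V_2|-c'\delta^2|V_2|^2+|V_2|^2.\]
The right side is positive definite for small $\delta$.
\end{proof}

A holomorphic sphere is {\bf regular} if its linearized Cauchy-Riemann operator is onto.

\begin{proposition}\label{prop:regular}
If $e(y)=0$ and $de_y$ is onto, then the copy of $C$ over $y$ is a regular $J_e$-holomorphic sphere.
\end{proposition}

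\begin{proof}
Let $L$ be the linearized operator. The projection to $Y$ is holomorphic and constant on $C$. Hence $L$ covers the operator $\bar\partial$ on the trivial bundle $C\times T_yY$, which is onto. It remains to show that every $(0,1)$-form $\nu$ with vertical values is in the image of $L$.

By Proposition \ref{prop:sections}, $\nu=\bar\partial V$ for a section $V$ of $TQ|_C$. The function $dz(V)$ is holomorphic, hence constant, and so it equals $de_y(V_2)$ for some $V_2\in T_yY$. The pair $(V_2,V)$ is a section of $T(e^*Q)|_C$ tangent to a family of maps each of which lies in one fiber. On such maps the Cauchy-Riemann operators of $e^*Q$ and $Q$ agree. Therefore $L(V_2,V)=\nu$.
\end{proof}

\subsection{The Hopf class of McDuff and Smith-Ward}
We recall the class from \cite{McDuff87} and \cite[Section 2.2]{SW}, in a de Rham form suited to our computation. Let $X$ be a manifold with $H^3(X;\RR)=0$, and let $x\in H^2(X;\RR)$ satisfy $x^2=0$. Consider an oriented $S^2$-bundle $\pi:U\to P$ and a map $\ev:U\to X$ such that $\ev^*x$ vanishes on the fibers. Here $P$ may have boundary.

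By Leray-Hirsch, $\pi^*$ is an isomorphism on $H^1$, and $\ev^*x=\pi^*b(x)$ for a unique class $b(x)\in H^2(P;\RR)$. Choose forms $\sigma$ and $\mu$ representing $x$ and $b(x)$, and choose primitives
\[d\beta=\sigma\wedge\sigma\ \text{ on }X,\qquad d\alpha=\ev^*\sigma-\pi^*\mu\ \text{ on }U.\]
The $3$-form $\theta=\ev^*\beta-\alpha\wedge(\ev^*\sigma+\pi^*\mu)$ has $d\theta=\pi^*(\mu\wedge\mu)$. Thus its fiber integral is closed, and defines the {\bf Hopf class}
\[h(x):=[\pi_*\theta]\in H^1(P;\RR).\]

\begin{proposition}\label{prop:natural}
The class $h(x)$ does not depend on the choices. Consequently, $h$ and $b$ commute with pulling back the family, and with maps $X\to X'$ between manifolds satisfying the above assumptions.
\end{proposition}

\begin{proof}
Two choices of $\beta$ differ by an exact form. Two choices of $\alpha$ differ by $\pi^*\lambda+df$ with $\lambda$ closed. The first term does not affect $\pi_*\theta$, because $\ev^*\sigma+\pi^*\mu$ has integral zero on the fibers. The second changes $\theta$ by an exact form.

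Replacing $(\mu,\alpha)$ by $(\mu+d\lambda,\alpha-\pi^*\lambda)$ adds to $\theta$ the form
\[-\alpha\wedge\pi^*d\lambda+\pi^*\lambda\wedge(\ev^*\sigma+\pi^*\mu+\pi^*d\lambda),\]
whose fiber integral is zero. Lastly, replacing $(\sigma,\beta,\alpha)$ by
\[(\sigma+d\lambda,\ \beta+\lambda\wedge(2\sigma+d\lambda),\ \alpha+\ev^*\lambda)\]
adds $d(\alpha\wedge\ev^*\lambda)$ to $\theta$. Naturality follows by pulling back all the choices.
\end{proof}

The spheres of class $A$ acquire a Hopf class when they travel around $Q_0$.

\begin{proposition}\label{prop:hopf}
Let $z:P\to S^1\subseteq\CC^*$ and $\eta:P\to S$ be smooth. For the family $P\times S_0\to Q$ given in the trivialization (\ref{eq:triv}) by $(m,\xi)\mapsto(z(m),\xi,\eta(m))$, we have
\[b(t)=\eta^*[\omega_S],\qquad h(t)=z^*\iota,\]
where $\iota$ is a fixed generator of $H^1(S^1;\ZZ)$.
\end{proposition}

\begin{proof}
By naturality we may assume $P=S^1\times S$. Take $\sigma=\kappa_{2,1}$, $\mu=\omega_S$ and $\alpha=0$. This gives the first formula, and shows that the value of $h(t)$ on $S^1$ is $\int_{S^1\times S_0\times pt}\beta$. The form $\beta$ is closed over $|z|\geq\frac12$, so Stokes' theorem yields
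\[\int_{S^1\times S_0\times pt}\beta=\int_{S^1\times S_0\times S}\beta\wedge\omega_S=\int_{Q|_{|z|\leq1}}\sigma^3=\int_{\overline Q}\sigma^3.\]
Here $\overline Q\to\CC\PP^1\times S_0$ is the extension of $Q$ over $z=\infty$ determined by (\ref{eq:triv}), and $\sigma$ is extended by $\omega_S$.

In the coordinates $[u:v:zw]$, formula (\ref{eq:triv}) does not involve $z$. Hence $\overline Q$ is the bundle of lines in
\[E=\ker\big(\OO^2\oplus\OO(-1,0)\to\OO(0,2)\big).\]
Let $g$ be the pullback of the positive generator from the $z$-line, and let $\zeta$ be the first Chern class of the dual tautological bundle. From $c(E)=(1-g)(1-2s)$ we get $\zeta^2=(2s+g)\zeta-2sg$. It follows that
\[(\zeta-s)^2=g\zeta-2sg,\qquad g(\zeta-s)^2=0,\qquad(\zeta-s)^3=-sg\zeta.\]
The classes $[\sigma]$ and $\zeta-s$ both restrict to $t$ on $Q$, so they differ by a multiple of $g$. Therefore $\int_{\overline Q}\sigma^3=-1$.
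\end{proof}

\section{Dimension $2n$}
Let $n\geq5$ and $M=S_0\times\cdots\times S_{n-1}$, and write $x_j=[\omega_j]$. Fix pairwise distinct positive integers $a_0,\dots,a_{n-1}$ with $a_0=a_3+1$, and put
\[\mathbf a:=\sum_j a_jx_j,\qquad D:=[S_0]-[S_3]\in H_2(M;\ZZ).\]
Then $\mathbf a(D)=1$ is the least positive area of any integral class. A holomorphic sphere in class $D$ can therefore neither be a multiple cover nor break into several components. In this situation, the transversality and compactness theorems take the following form.

\begin{theorem}[{\cite[Chapters 3 and 5]{MSJ}}]\label{thm:moduli}
Let $\Omega$ be a symplectic form in the class $\mathbf a$ with $c_1(D)=0$. There are $\Omega$-tame $J$ for which all $J$-holomorphic spheres in class $D$ are regular. For each such $J$, the space $P_J$ of unparametrized spheres in class $D$ is a closed manifold of dimension $2n-6$, with an orientation determined by the linearized operators. Any two such spaces are joined by a compact oriented cobordism, over which the universal $S^2$-bundle and its evaluation map extend.
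\end{theorem}

We have $H^3(M;\RR)=0$ and $x_j^2=0$, and $x_j(D)=0$ for $j\neq0,3$. So for $\Omega$ as in Theorem \ref{thm:moduli} we may define
\[I(\Omega):=\int_{P_J}h(x_1)\,h(x_2)\,b(x_1)\prod_{j=5}^{n-1}b(x_j).\]
The integrand has degree $2n-6$. It extends over the cobordisms by Proposition \ref{prop:natural}, so $I(\Omega)$ does not depend on $J$.

\begin{corollary}\label{cor:invariant}
If two forms as in Theorem \ref{thm:moduli} are symplectomorphic, they have the same invariant $I$. If such a form is symplectomorphic to a product form, then its invariant is zero.
\end{corollary}

\begin{proof}
A class in $H^2(M;\ZZ)$ has square zero only if it is a multiple of some $x_j$. Hence every diffeomorphism permutes the $x_j$ up to sign. If it preserves $\mathbf a$, it acts trivially on cohomology, because the $a_j$ are positive and distinct. Transporting $J$ by the symplectomorphism and applying Proposition \ref{prop:natural} gives the first claim.

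For the same reason, a product form symplectomorphic to $\Omega$ has the areas $a_j$ in some order. It is thus symplectomorphic to $\sum a_j\omega_j$. For the product complex structure $P_J$ is empty, since $D$ has degree $-1$ over $S_3$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
We use three pullbacks of $Q$, with fibers $S_1,S_2,S_3$. The first two create the Hopf classes. The third degenerates along Lagrangian tori, whose number can be increased without changing any area.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We treat $n=5$ until the last step.

\medskip\noindent{\bf Step 1: the areas and a $6$-manifold.}
Let $\rho$ be a large integer, to be specified in Step 3 independently of all other choices. Put
\[a_1=1,\qquad a_2=24\rho,\qquad a_3=a_2+1,\qquad a_0=a_2+2,\]
and let $a_4>a_0$ be an integer. For $j=2,4$, use action-angle coordinates on $S_j$ away from the poles:
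\[a_j\omega_j=dp_j\wedge dq_j,\qquad|p_j|<a_j/2,\quad q_j\in\RR/\ZZ.\]
Fix a function $\psi$ equal to $1$ on $[-\frac13,\frac13]$ and to $0$ near $\pm\frac12$. Define
\[e_2:=\psi(p_4/a_4)\,e^{2\pi iq_4}:S_4\to\CC,\qquad W:=e_2^*Q.\]
As a function on the sphere, $e_2$ does not depend on $a_4$. So $|de_2|=O(a_4^{-1/2})$ in the round metric of area $a_4$. We fix $a_4$ so large that, by Proposition \ref{prop:tame}, the form
\[\omega_W:=a_0\omega_0+\kappa_{a_0,a_2}+a_4\omega_4\]
tames $J_{e_2}$.

Call the fiber sphere of this pullback $S_2$. Over the annulus $|p_4|<a_4/3$, the trivialization (\ref{eq:triv}) identifies $W$ with an open part of $S_0\times S_2\times S_4$, with its product form and product complex structure. Write $p=p_2+ip_4$ and $r=|p|/\rho$. Then $W$ contains $S_0\times Y$, where
\[Y:=\{r<6\}\subseteq S_2\times S_4,\qquad\omega_Y=dp_2\wedge dq_2+dp_4\wedge dq_4.\]
The level sets of $p$ in $Y$ are Lagrangian tori with coordinates $q_2,q_4$.

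\medskip\noindent{\bf Step 2: the forms.}
Fix a function $\chi(r)$ equal to $1$ for $r\leq2$ and to $0$ for $r\geq3$, and set
\[e_1:=\chi(r)e^{2\pi iq_2}+1-\chi(r).\]
Given $k\geq1$, choose a smooth complex function $e_3$ of $p$ alone such that
\begin{itemize}
\item $e_3=(p/|p|)^k$ for $1\leq r\leq4$, and $e_3=1$ for $r\geq5$;
\item the zeros of $e_3$ with $r<1$ are $k$ points $c_1,\dots,c_k$, and $e_3=p-c_m$ near $c_m$;
\item the zeros with $4<r<5$ are nondegenerate.
\end{itemize}
The second condition can be met because the winding number along $r=1$ is $k$. We regard $e_1,e_3$ as functions on $S_0\times Y$ and extend them by $1$ to $W$. Observe that
\begin{equation}\label{eq:disjoint}
\{|e_1|\leq\tfrac12\}\subseteq\{2<r<3\},\qquad\{|e_3|\leq\tfrac12\}\subseteq\{r<1\}\cup\{4<r<5\}.
\end{equation}

For $j=1,3$, the function $e_j$ and the projection to $S_0$ give a map $W\to\CC\times S_0$. Pull back the $\CC\PP^1$-bundle $Q$ by this map, and call its fiber $S_j$. Let $M_k$ be the fiber product of these two bundles over $W$. It comes with three maps $f_1,f_2,f_3:M_k\to Q$, where $f_2$ factors through $W$. Define the closed form
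\[\Omega_k:=\omega_W+f_1^*\kappa_{2,1}+f_3^*\kappa_{a_0,a_3}.\]
Applying (\ref{eq:smooth}) three times identifies $M_k$ with $M=S_0\times\cdots\times S_4$ in such a way that $f_j^*t=x_j$. Hence $[\Omega_k]=\mathbf a$ for every $k$. We put $\Omega_0=\sum a_j\omega_j$.

\medskip\noindent{\bf Step 3: nondegeneracy.}
Positive functions $\varphi_2(p),\varphi_4(p)$ define a compatible structure on $Y$ by
\[J_Y\partial_{p_j}=\varphi_j\,\partial_{q_j},\qquad\text{so that}\qquad|dp_j|^2=\varphi_j^{-1},\quad|dq_j|^2=\varphi_j.\]
The round structure is of this kind. We choose the $\varphi_j$ to be the round ones near $r=6$, and to satisfy
\[\varphi_2=\varphi_4=\begin{cases}1/\rho&\text{for }2\leq r\leq3,\\ \Lambda&\text{for }r\leq1\text{ and for }4\leq r\leq5,\end{cases}\]
where $\Lambda$ is a constant.

On the first region $|dr|^2=|dq_2|^2=1/\rho$. Thus $|de_1|\leq c\rho^{-1/2}$ there, with $c$ depending only on $\chi$. The condition on $\rho$ announced in Step 1 is $c\rho^{-1/2}\leq\delta_{2,1}$. On the second region $|de_3|=O(\Lambda^{-1/2})$, because $e_3$ does not depend on $q_2,q_4$. We take $\Lambda$ so large that $|de_3|\leq\delta_{a_0,a_3}$ there. The constant $\Lambda$ depends on $k$, but the areas do not.

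Let $J_W$ be the product of the complex structure of $S_0$ with $J_Y$ on $S_0\times Y$, and $J_{e_2}$ on the rest of $W$. It is tamed by $\omega_W$. By (\ref{eq:disjoint}), $M_k$ is covered by open sets of the following three kinds.
\begin{itemize}
\item Over $\{|e_3|>\frac12\}\subseteq Y$, it is $e_1^*Q\times S_3$, and
\[\Omega_k=(a_0\omega_0+\kappa_{2,1}+\omega_Y)+a_3\omega_3.\]
\item Over $\{|e_1|>\frac12\}\subseteq Y$, it is $e_3^*Q\times S_1$, and
\[\Omega_k=(a_0\omega_0+\kappa_{a_0,a_3}+\omega_Y)+\omega_1.\]
\item Over $\{|e_1|,|e_3|>\frac12\}\subseteq W$, it is a product with $S_1\times S_3$, and
\[\Omega_k=\omega_W+\omega_1+a_3\omega_3.\]
\end{itemize}
On these sets take the products of $J_{e_1}$, $J_{e_3}$ and $J_W$, respectively, with the complex structures of the remaining spheres. They agree on overlaps, and define an almost complex structure $J$ for which $M_k\to(W,J_W)$ is holomorphic. By Proposition \ref{prop:tame}, $\Omega_k$ tames $J$. In particular, $\Omega_k$ is symplectic.

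\medskip\noindent{\bf Step 4: deformation to a product.}
We use Thurston's lemma \cite{Thurston} in this form: on a compact fiber bundle over a symplectic base, any compact family of closed $2$-forms which are nondegenerate on the fibers becomes symplectic after adding one sufficiently large multiple of the base form.

The forms $\Omega_k+R\omega_W$ tame $J$ for all $R\geq0$. Replace $e_j$ by $(1-\lambda)e_j+\lambda$ for $j=1,3$ and $\lambda\in[0,1]$, identifying all the resulting bundles by (\ref{eq:smooth}). The form $f_1^*\kappa_{2,1}+f_3^*\kappa_{a_0,a_3}$ stays nondegenerate on the fibers over $W$. For large $R$ we therefore get a path of symplectic forms from $\Omega_k$ to $(1+R)\omega_W+\omega_1+a_3\omega_3$.

In the same way, $\omega_W+R'(\omega_0+\omega_4)$ tames $J_{e_2}$ for all $R'\geq0$. Moving $e_2$ to $1$ with $R'$ large deforms $\omega_W$ to a positive combination of $\omega_0,\omega_2,\omega_4$. After rescaling the factors we arrive at $\Omega_0$. It follows that $c_1(\Omega_k)=2\sum x_j$. So $c_1(D)=0$, and $I(\Omega_k)$ is defined.

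\medskip\noindent{\bf Step 5: the spheres in class $D$.}
Consider a $J$-holomorphic sphere in class $D$ and its projection to $W$. For every tangent vector $V$ of $W$ we have $\omega_4(V,J_WV)\geq0$, with equality only if $V$ projects to zero in $S_4$. Since $x_4(D)=0$, the sphere lies over one point of $S_4$.

Suppose this point is outside the annulus $|p_4|<a_4/3$. Then $e_3=1$ along the sphere, which therefore maps holomorphically to $S_3$ with degree $x_3(D)=-1$. This is impossible.

So the projection to $W$ lies in a fiber $S_0\times S_2$, on which $J_W$ is a product. As $x_0(D)=1$ and $x_2(D)=0$, it is an isomorphism onto $S_0\times\{y\}$ for a point $y\in S_2\times S_4$. Our sphere is thus a pair of holomorphic sections, one of $Q_{e_1(y)}$ in class $A$ and one of $Q_{e_3(y)}$ in class $A-B$. By Proposition \ref{prop:sections}, $e_3(y)=0$ and the second section is $C$. Then $|e_1(y)|=1$, and the first section is given by a point of $S_1$. Conversely, all these pairs are $J$-holomorphic spheres in class $D$. Hence
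\[P_J=\bigsqcup_{e_3(c)=0}T_c\times S_1,\qquad T_c:=\{p=c\}\subseteq Y.\]
Near each of these spheres $(M_k,J)$ is $e_3^*Q\times S_1$. So they are all regular by Proposition \ref{prop:regular}.

\medskip\noindent{\bf Step 6: the invariant.}
On $T_c$ both $e_1$ and $e_2$ have modulus one. Composing the evaluation map with $f_1$ or $f_2$ therefore gives a family as in Proposition \ref{prop:hopf}. By Proposition \ref{prop:natural}, on $T_c\times S_1$ we obtain
\[h(x_1)=e_1^*\iota,\qquad h(x_2)=e_2^*\iota,\qquad b(x_1)=[\omega_1].\]
If $c$ is a zero with $4<r<5$, then $e_1=1$ on $T_c$ and this component contributes nothing. If $c=c_m$, then $e_1=e^{2\pi iq_2}$ and $e_2=e^{2\pi iq_4}$. The integrand is then $[dq_2\wedge dq_4\wedge\omega_1]$, and the contribution is $\pm1$.

These $k$ signs agree. Indeed, translation in $p$ from a neighborhood of $T_{c_m}$ to a neighborhood of $T_{c_{m'}}$ preserves $e_1$, $e_3$ and $J_Y$. It lifts to an isomorphism of almost complex manifolds between neighborhoods of the corresponding spheres. The induced map of components of $P_J$ preserves the orientation, and it is the identity in the coordinates $q_2,q_4$ and on $S_1$. We conclude that
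\[|I(\Omega_k)|=k.\]

For $n>5$, choose distinct integers $a_5,\dots,a_{n-1}>a_4$, add $\sum_{j\geq5}a_j\omega_j$ to each $\Omega_k$, and use the product almost complex structure. The spheres remain regular, and $P_J$ is multiplied by $S_5\times\cdots\times S_{n-1}$. The classes $h(x_1),h(x_2),b(x_1)$ are pulled back from the old moduli space, while $b(x_j)=[\omega_j]$ for $j\geq5$. So $|I(\Omega_k)|=k$ still holds. Corollary \ref{cor:invariant} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kahler}]
If $\Omega_k$ is K\"ahler, then $\mathbf a$ is the first Chern class of an ample line bundle. The Chern classes of $\Omega_k$ are those of $\Omega_0$, so by Riemann-Roch the Hilbert polynomial does not depend on $k$. By Matsusaka's theorem \cite{Matsusaka}, polarized complex manifolds with a given Hilbert polynomial fall into finitely many deformation families. Within one family, the K\"ahler forms in the class of the polarization are symplectomorphic by Moser's argument. Since the $\Omega_k$ are pairwise non-symplectomorphic, only finitely many of them can occur.
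\end{proof}

In contrast with the examples of \cite{Ning}, all the $\Omega_k$ have the same Gromov width, namely $1$. The $J$-holomorphic spheres in the class $[S_1]$, which has the minimal area $1$, are the fibers of the first pullback of $Q$. They are regular and exactly one passes through each point, so Gromov's argument \cite{Gromov} bounds the width by $1$. For the opposite inequality, a polydisc with all factors of area $1$ fits in the region $|p_2|>6\rho$, $|p_4|<a_4/3$, where $\Omega_k$ is a product form.

\begin{thebibliography}{McD90}
\bibitem[AM00]{AM} M. Abreu and D. McDuff, \emph{Topology of symplectomorphism groups of rational ruled surfaces}, J. Amer. Math. Soc. \textbf{13} (2000), 971--1009.

\bibitem[Gom04]{Gompf} R. Gompf, \emph{Toward a topological characterization of symplectic manifolds}, J. Symplectic Geom. \textbf{2} (2004), 177--206.

\bibitem[Gro85]{Gromov} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

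\bibitem[LL95]{LiLiu} T.-J. Li and A. Liu, \emph{Symplectic structure on ruled surfaces and a generalized adjunction formula}, Math. Res. Lett. \textbf{2} (1995), 453--471.

\bibitem[LM96]{LM} F. Lalonde and D. McDuff, \emph{The classification of ruled symplectic $4$-manifolds}, Math. Res. Lett. \textbf{3} (1996), 769--778.

\bibitem[Mat72]{Matsusaka} T. Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. \textbf{94} (1972), 1027--1077.

\bibitem[McD87]{McDuff87} D. McDuff, \emph{Examples of symplectic structures}, Invent. Math. \textbf{89} (1987), 13--36.

\bibitem[McD90]{McDuff90} D. McDuff, \emph{The structure of rational and ruled symplectic $4$-manifolds}, J. Amer. Math. Soc. \textbf{3} (1990), 679--712.

\bibitem[MS12]{MSJ} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second ed., Amer. Math. Soc., 2012.

\bibitem[MS17]{MSbook} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, third ed., Oxford University Press, 2017.

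\bibitem[Nin25]{Ning} S. Ning, \emph{Cohomologous symplectic forms with different Gromov widths}, arXiv preprint, May 2025.

\bibitem[Rua94]{Ruan} Y. Ruan, \emph{Symplectic topology on algebraic $3$-folds}, J. Differential Geom. \textbf{39} (1994), 215--227.

\bibitem[Sal13]{Salamon} D. Salamon, \emph{Uniqueness of symplectic structures}, Acta Math. Vietnam. \textbf{38} (2013), 123--144.

\bibitem[SW26]{SW} I. Smith and A. Ward, \emph{Mapping-space Gromov--Witten classes and the Fano variety of lines}, arXiv:2611.05324, 2026.

\bibitem[Tau95]{Taubes} C. H. Taubes, \emph{The Seiberg-Witten and Gromov invariants}, Math. Res. Lett. \textbf{2} (1995), 221--238.

\bibitem[Thu76]{Thurston} W. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. \textbf{55} (1976), 467--468.
\end{thebibliography}

\end{document}
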